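# Representations of dimension at most three and the recognition of lens spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of a compact orientable 3-manifold is either abelian or has an irreducible complex representation of dimension 2 or 3. The bound 3 is sharp. It follows that recognizing lens spaces lies in coNP, as conjectured by Hoffman and Petersen, under the same number-theoretic hypothesis that is currently used for the 3-sphere. The same holds for recognizing 3-manifolds with finite fundamental group.

## 1. Introduction

All 3-manifolds are connected. Lens spaces include $S^3$ but not $S^1\times S^2$.

Hoffman and Petersen [HP, Conjecture 1.1(2)] conjectured that recognizing lens spaces from a triangulation lies in coNP. Kuperberg's method [Ku] turns a non-abelian representation into a *fixed* algebraic group into a short certificate. This leads to the following question.

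> Is there an $N$ such that every non-abelian fundamental group of a compact orientable 3-manifold has a non-abelian representation in $GL_N(\mathbb C)$?

### Previous results

* Zentner [Ze] found irreducible $SL_2(\mathbb C)$ representations for all integer homology spheres other than $S^3$. Ghosh, Sivek and Zentner [GSZ] extended this to $H_1\cong(\mathbb Z/2)^r$ or $(\mathbb Z/3)^r$, with the exceptions $\#^r\mathbb{RP}^3$ and $\pm L(3,1)$.
* No such theorem holds for arbitrary homology. Motegi [Mo] constructed toroidal manifolds whose $SL_2(\mathbb C)$ representations are all abelian. One of them has $H_1=\mathbb Z/37$.
* Daemi, Iida and Scaduto [DIS] constructed non-abelian $SU(3)$ representations of knot groups, and $PU(3)$ representations of closed manifolds with prescribed class in $H^2(Y;\mathbb Z/3)$. Three-manifold groups were recently proved linear [Wi, WY], but to my knowledge with no uniform bound on the dimension.
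* Recognizing lens spaces and recognizing elliptic manifolds lie in NP [LS]. The Hoffman–Petersen conjecture holds for Seifert fibered input [HP].
* Recognizing $S^3$ lies in coNP under the generalized Riemann hypothesis [Ze]. Baldwin and Sivek [BS] showed that the following weaker hypothesis suffices.

**Hypothesis (QRH).** There is $\epsilon>0$ such that no Dedekind zeta function has a zero with real part greater than $1-\epsilon$.

As reported in [BS], Cureton and Thorner have announced a Lean-formalized proof of (QRH). I have not checked that proof, and I follow [BS] in keeping (QRH) as an explicit hypothesis.

### New results

**Theorem A.** *Let $Y$ be a compact orientable 3-manifold with non-abelian fundamental group. Then $\pi_1Y$ has an irreducible complex representation of dimension 2 or 3.*

Both dimensions are needed. Every two-dimensional representation of Motegi's manifold with $H_1=\mathbb Z/37$ is a twist of an $SL_2(\mathbb C)$ representation by a character, and so is abelian. The quaternion group $\pi_1(S^3/Q_8)$ has no irreducible representation of dimension 3.

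**Theorem B.** *The representation can be chosen unitary if $Y$ is closed and either has zero simplicial volume (for example, is a graph manifold), or is irreducible with $b_1(Y)>0$.*

Theorems A and B are unconditional.

**Theorem C.** *Assume (QRH).*

1. *A compact orientable 3-manifold with $n$ tetrahedra and non-abelian fundamental group has a non-abelian finite quotient of that group of order at most $e^{\mathrm{poly}(n)}$.*
2. *Deciding whether a triangulated closed 3-manifold is a lens space lies in coNP.*
3. *Deciding whether a triangulated closed 3-manifold has finite fundamental group lies in coNP.*

By [LS], the problems in (2) and (3) then lie in NP ∩ coNP. Part (1) is proved in [BS, Theorem 2.3] for hyperbolic manifolds, knot complements in $S^3$, and integer homology spheres.

### Method

The strategy comes from [GSZ]. Pinching maps and Rong's theorem reduce the problem to a minimal toroidal counterexample $M_1\cup_TM_2$. Instanton homology then supplies a path of two-dimensional representations of each piece.

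In Motegi's examples these paths do not meet in the character variety of $T$. We instead place the two families in *overlapping* blocks of $U(3)$, namely $U(2)\times U(1)$ on $M_1$ and $U(1)\times U(2)$ on $M_2$. After twisting by characters, the gluing map disappears from the matching equations. What remains is the fact that a path from the bottom to the top of a square meets every path from its left side to its right side. Representations that are reducible but non-abelian on both sides also occur in Boden and Himpel's study of the $SU(3)$ Casson invariant of spliced homology spheres [BH].

## 2. Preliminaries

Write $e(x)=e^{2\pi ix}$. A *knot manifold* is a compact orientable irreducible 3-manifold $M$ with $b_1(M)=1$ whose boundary is an incompressible torus. Then $H_2(M;\mathbb Z)=0$.

The kernel of $H_1(\partial M)\to H_1(M)$ is generated by a class $\Lambda=o\lambda$, where $\lambda$ is primitive and $o\ge1$ is its order in $H_1(M)$. A generator of $H^1(M;\mathbb Z)$ restricts on $\partial M$ to intersection with $\pm\Lambda$. We write $M(\gamma)$ for the Dehn filling along a slope $\gamma$.

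### Quoted results

Besides geometrization and standard JSJ theory, we use the following.

**(Q1) Degree-one maps.** If $Y=M_1\cup_TM_2$ and $\lambda_2$ is null-homologous in $M_2$, there is a degree-one map $Y\to M_1(\lambda_2)$ that is the identity on $M_1$ [GSZ, Proposition 4.2]. In an infinite sequence $Y_1\to Y_2\to\cdots$ of degree-one maps of closed oriented 3-manifolds, all but finitely many maps are homotopy equivalences [Ro, Theorem 3.9].

**(Q2) Volume** [Th, So, NZ]. Normalize simplicial volume so that $\|Y\|$ is the sum of the volumes of the hyperbolic pieces of $Y$. A map $Y\to Y'$ of degree $d$ gives $\|Y\|\ge |d|\,\|Y'\|$. Hyperbolic volumes form a well-ordered set, and hence so do their finite sums. If $M$ is a hyperbolic knot manifold, then for large $n$ the orbifold $M(\gamma)$ with cone angle $2\pi/n$ along the core is hyperbolic, of volume less than $\operatorname{vol}M$.

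**(Q3) Boundary slopes** [CGLS, Theorem 2.0.3]. If $r$ is a boundary slope of a knot manifold $M$, then one of the following holds:

1. $M(r)$ is Haken, and in particular irreducible;
2. $M(r)$ is a connected sum of two lens spaces;
3. $M$ contains a closed incompressible surface that remains incompressible in $M(s)$ whenever $|r\cdot s|>1$;
4. $M$ fibers over $S^1$ with planar fiber of boundary slope $r$.

**(Q4) Branched covers.** For $n\geq3$, the $n$-fold cyclic branched cover of a hyperbolic knot in $S^3$ is hyperbolic, except for the figure-eight knot with $n=3$ [BP]. The figure-eight complement has the least volume among orientable cusped hyperbolic 3-manifolds [CM].

**(Q5) Non-vanishing** [KM, Theorem 7.21]. Let $Y$ be closed, oriented and irreducible. Let $\Sigma\subset Y$ be a connected, non-separating, Thurston norm minimizing surface of genus $g$, and let $w\in H^2(Y;\mathbb Z)$ be odd on $\Sigma$. Then the instanton homology $I^w(Y;\mathbb C)$ is nonzero. If $g\ge2$, then $2g-2$ is an eigenvalue of the operator $\mu(\Sigma)$.

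**(Q6) Traceless representations** [KM, Theorem 7.17]. The group of a nontrivial knot in $S^3$ has an irreducible $SU(2)$ representation in which the meridian has trace zero.

**(Q7) Knots in lens spaces** [GSZ, Proposition 9.4], based on [HL]. If $K$ is a null-homologous knot in a lens space $L$ and is not an unknot, then $I^w(L_0(K))\ne0$, where $w$ is dual to a meridian.

**(Q8) The pillowcase** [Ze, §7], [GSZ, Proposition 3.1]. Let $M$ be the exterior of a null-homologous knot, with meridian $\mu$ and longitude $\lambda$. Let $S\subset\mathbb R^2$ consist of the points $(\alpha,\beta)$ for which some $SU(2)$ representation of $\pi_1M$ satisfies
$$\mu\mapsto\operatorname{diag}(e(\alpha),e(-\alpha)),\qquad \lambda\mapsto\operatorname{diag}(e(\beta),e(-\beta)).$$
Suppose that $I^w(M(\lambda))\neq0$ for $w$ dual to $\mu$, and that $S$ contains neither $P=(0,\frac12)$ nor $Q=(\frac12,\frac12)$. Then the image of $S$ separates $P$ from $Q$ in the pillowcase $\mathbb R^2/(\mathbb Z^2\rtimes\{\pm1\})$.

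### Elementary constructions

Call a projective representation in $PGL_2(\mathbb C)$ *irreducible* if it has no fixed point on $\mathbb{CP}^1$. Any linear lift of it is then irreducible. We identify $SO(3)$ with $PU(2)$, and set $J=\begin{pmatrix}0&1\\1&0\end{pmatrix}$.

**Lemma 1.** *Let $X$ be a compact connected manifold and $\pi=\pi_1X$.*

(a) *A free product of two nontrivial finitely generated abelian groups has an irreducible $U(2)$ representation.*

(b) *If $H_2(X;\mathbb Z)=0$, every representation of $\pi$ in $PGL_2(\mathbb C)$ lifts to $GL_2(\mathbb C)$, and every representation in $SO(3)$ lifts to $U(2)$.*

(c) *For $a,b\ge2$ and $c\ge 0$, $c\ne1$, the group $\langle x,y\mid x^a,y^b,(xy)^c\rangle$ has an irreducible projective representation in $SO(3)$.*

(d) *If $a,b\in H^1(X;\mathbb F_2)$ are independent and $a\cup b$ vanishes on $H_2(X;\mathbb Z)$, then $\pi$ has an irreducible $U(2)$ representation.*

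(e) *Let $a:\pi\to\mathbb Z/2$ be nonzero, let $\mathbb R_a$ be the corresponding sign module, and let $u\in Z^1(\pi;\mathbb R_a)$. For $s\in\mathbb R$,*
$$\rho_s(g)=\operatorname{diag}\big(e(su(g)),e(-su(g))\big)\,J^{a(g)}$$
*is a $U(2)$ representation. It is irreducible if $2su(g)\notin\mathbb Z$ for some $g\in\ker a$.*

*Proof.* (a) Take a nontrivial unitary character $\chi_i$ of each factor. Conjugate the two representations $\chi_i\oplus1$ so that they have no common eigenline.

(b) For $A=\mathbb C^*$ or $U(1)$, the obstruction lies in $H^2(\pi;A)\subset H^2(X;A)=\operatorname{Hom}(H_2X,A)$.

(c) By passing to a quotient we may assume $c\ge2$. If $(a,b,c)\ne(3,3,3)$, take the three angles $\pi\lfloor n/2\rfloor/n$ for $n=a,b,c$. They lie in $[\pi/3,\pi/2]$ and have sum greater than $\pi$, so they are the angles of a spherical triangle. For $(3,3,3)$, take the spherical triangle with angles $\pi/3,\pi/3,2\pi/3$. The rotations about the vertices through twice the angles give the representation. They are nontrivial and have distinct axes.

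(d) The map $g\mapsto J^{a(g)}\operatorname{diag}(1,-1)^{b(g)}$ is an irreducible projective representation. Its obstruction to lifting, as in (b), is $(-1)^{a\cup b}\in\operatorname{Hom}(H_2X,U(1))$, which vanishes.

(e) The cocycle identity says that $\rho_s$ is a homomorphism. Under the stated condition, its image contains a non-scalar diagonal matrix and an antidiagonal matrix. ∎

When a rational homology sphere is a union $Y=M_1\cup_TM_2$ of knot manifolds, we write $\Lambda_i=o_i\lambda_i\in H_1(T)$ for the classes associated with $M_i$. They are linearly independent.

**Lemma 2.** *Let $Y=M_1\cup_TM_2$ be as above, and let $\{i,j\}=\{1,2\}$.*

(a) *A complex representation of $H_1(T)$ that kills $\Lambda_j$ extends to $\pi_1M_j$.*

(b) *If $\rho$ is a representation of $\pi_1M_i$ and $\rho(\Lambda_j)$ is scalar, then some twist of $\rho$ by a character extends to $\pi_1Y$.*

*Both statements also hold for unitary representations.*

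*Proof.* (a) The image lies in a divisible abelian group $D$ of matrices. In the unitary case, take a maximal torus. In general, take the group of units of the commutative algebra generated by the image. The homomorphism to $D$ extends from the subgroup $H_1(T)/\langle\Lambda_j\rangle$ to all of $H_1(M_j)$.

(b) The class $\Lambda_j$ has infinite order in $H_1(M_i)$. We may therefore twist $\rho$ so that it kills $\Lambda_j$, and then apply (a). ∎

## 3. Gluing in overlapping blocks

A *boundary pair* of a knot manifold $M$ is a pair $(x,x')$ of characters $H_1(\partial M)\to U(1)$ such that $x\oplus x'$ extends to a representation $\pi_1M\to U(2)$. If $x(\Lambda)\ne1$, every such extension is non-abelian, and hence irreducible.

A *crossing* of $M$ is a continuous path $(x_s,x'_s)$, $s\in[0,1]$, of boundary pairs such that $x_s(\Lambda)=e(h(s))$ for a continuous function $h$ satisfying
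$$h(0)=0,\qquad h(1)=1,\qquad 0<h(s)<1\ \text{ for }0<s<1.$$

**Proposition 3.** *Let $Y=M_1\cup_TM_2$ be a rational homology sphere with no irreducible $U(2)$ representation. Suppose that $M_1$ has a crossing $(x_s,x'_s)$, and that $M_2$ has a crossing $(z_t,z'_t)$ with*
$$z_t(\Lambda_1)\ne z'_t(\Lambda_1)\quad\text{for all }t\in[0,1].\tag{1}$$
*Then $\pi_1Y$ has an irreducible $U(3)$ representation.*

*Proof.* Write $x_s(\Lambda_1)=e(h_1(s))$ and $z_t(\Lambda_2)=e(h_2(t))$ as in the definition of a crossing.

For $0<s<1$, Lemma 2(b) gives $x_s(\Lambda_2)\neq x'_s(\Lambda_2)$. Hence $(x_s/x'_s)(\Lambda_2)=e(k_1(s))$ for a continuous function $k_1:[0,1]\to[0,1]$ that maps $(0,1)$ into $(0,1)$. By (1), we also have $(z_t/z'_t)(\Lambda_1)=e(k_2(t))$ for a continuous function $k_2:[0,1]\to(0,1)$.

In the unit square, the path $(k_1(s),h_1(s))$ joins the bottom to the top, and the path $(h_2(t),k_2(t))$ joins the left side to the right side. So they meet. At a meeting point we have $h_1(s)=k_2(t)\in(0,1)$. Thus $0<s<1$, and then $h_2(t)=k_1(s)\in(0,1)$. Dropping the subscripts $s$ and $t$, we obtain
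$$(x/x')(\Lambda_2)=z(\Lambda_2)\neq1,\qquad (z/z')(\Lambda_1)=x(\Lambda_1)\neq1.\tag{2}$$
Let $\rho_1$ and $\rho_2$ be extensions of $x\oplus x'$ over $M_1$ and of $z\oplus z'$ over $M_2$. Both are irreducible.

Since $\Lambda_1$ and $\Lambda_2$ are independent, there is a character $y:H_1(T)\to U(1)$ with
$$y(\Lambda_1)=x(\Lambda_1),\qquad y(\Lambda_2)=z(\Lambda_2).$$
Define
$$y_1=yx'/x,\qquad y_2=y,\qquad y_3=yz'/z .$$
By (2), the characters $y/x$ and $y_3$ kill $\Lambda_1$, while $y/z$ and $y_1$ kill $\Lambda_2$. By Lemma 2(a), extend the first two over $M_1$ and the last two over $M_2$. Consider
$$\big((y/x)\otimes\rho_1\big)\oplus y_3\ \text{ on }M_1,\qquad y_1\oplus\big((y/z)\otimes\rho_2\big)\ \text{ on }M_2 .$$
After interchanging the two basis vectors of $\rho_1$, both restrict on $T$ to $\operatorname{diag}(y_1,y_2,y_3)$. They therefore define a representation $\pi_1Y\to U(3)$.

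Let $v_1,v_2,v_3$ be the standard basis. The proper nonzero subspaces invariant under $\pi_1M_1$ are $\langle v_1,v_2\rangle$ and $\langle v_3\rangle$. Those invariant under $\pi_1M_2$ are $\langle v_1\rangle$ and $\langle v_2,v_3\rangle$. No subspace is on both lists, so the representation is irreducible. ∎

**Proposition 4.** *Let $M$ be a knot manifold with $o=1$ and with a lens space filling $M(\gamma)$. Then $M$ has a crossing.*

*Proof.* Choose $\mu$ dual to $\lambda$, and write $\gamma=p\mu+q\lambda$ with $p\geq1$. Let $w\in H^2(M(\lambda))$ be dual to $\mu$.

We first show that $I^w(M(\lambda))\ne0$. If $p=1$, then $M$ is the exterior of a nontrivial null-homologous knot in $M(\gamma)$, so (Q7) applies.

If $p\ge2$, apply (Q3) to the boundary slope $\lambda$. Alternative 2 is impossible because $b_1(M(\lambda))=1$. Alternative 3 is impossible because $\pi_1M(\gamma)$ is finite. In alternative 4, a connected fiber would have $o=1$ boundary components and would be a disk, contradicting the incompressibility of $\partial M$. So $M(\lambda)$ is irreducible, and (Q5) applies.

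Now let $S$ be as in (Q8). Abelian representations show that $S$ contains the lines $\beta\in\mathbb Z$. Suppose $(\alpha,\beta)\in S$ and $p\alpha+q\beta\in\frac12\mathbb Z$. The corresponding representation sends $\gamma$ to $\pm I$, so its projective image is cyclic. It is therefore abelian, and $\beta\in\mathbb Z$.

Consider the parallelogram
$$\Pi=\Big\{\,0\le\beta\le1,\quad \tfrac q2\le p\alpha+q\beta\le\tfrac{p+q}2\,\Big\}.$$
Its left and right sides have midpoints $P$ and $Q$. We have just shown that $S$ meets these sides only in their endpoints. In particular $P,Q\notin S$.

A path in $\Pi\setminus S$ between these two sides could be prolonged along them to a path from $P$ to $Q$ that misses $S$. This would contradict (Q8). By planar duality, some component of the compact set $S\cap\Pi$ meets both the bottom and the top of $\Pi$.

The set $S$ is the preimage of a semialgebraic subset of $U(1)^2$. So $S\cap\Pi$ is triangulable, and its components are path connected. Take a path in it from the bottom to the top. Restrict to the part between its last visit to the bottom and its next visit to the top. This part is a crossing. ∎

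The next lemma will verify condition (1) at the ends of a crossing. It is a version of Klassen's observation [Kl] on reducible limits of irreducible representations.

Suppose that $M$ is a knot manifold with $H_1(M,\partial M)=0$. By duality $H_1(M)\cong\mathbb Z$, and so $o=1$. If $M(\gamma)$ is a lens space of order $p$, the core of the filling generates its fundamental group. The preimage of the core in $S^3$ is therefore a *knot* $\widetilde K$. Its exterior is the $p$-fold cyclic cover of $M$, and its meridian is a lift of $\gamma$.

**Lemma 5.** *In this situation, let $\rho:\pi_1M\to U(2)$ be a reducible limit of irreducible $U(2)$ representations $\rho_n$. Then $\rho(\gamma)^2$ is not scalar.*

*Proof.* Let $\pi'$ be the commutator subgroup of $\pi=\pi_1M$. Choose generators $t,g_1,\dots,g_k$ of $\pi$, where $t$ generates $H_1(M)$ and each $g_i$ lies in $\pi'$. The conjugates $t^jg_it^{-j}$ generate $\pi'$.

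Since $\rho$ is abelian and $\rho_n$ is not, the numbers $\varepsilon_n=\max_i\|\rho_n(g_i)-I\|$ are positive and tend to zero. After passing to a subsequence, the limit
$$f(g)=\lim_n\,(\rho_n(g)-I)/\varepsilon_n$$
exists for each $g_i$, and hence for all $g\in\pi'$. It is a nonzero homomorphism from $\pi'$ to the additive group of matrices, and it satisfies $f(tgt^{-1})=\rho(t)f(g)\rho(t)^{-1}$.

Suppose that $\rho(\gamma)^2=\rho(t)^{\pm2p}$ is scalar. Then $f$ extends to a homomorphism on $\pi'\rtimes\langle t^{2p}\rangle$, so this group has first Betti number at least 2. But it is the fundamental group of the double cover of the exterior of $\widetilde K$. That cover has $b_1=1$, because the double branched cover of a knot in $S^3$ is a rational homology sphere. ∎

## 4. Positive first Betti number

**Proposition 6.** *Let $Y$ be closed, orientable and irreducible, with $b_1(Y)>0$. If $\pi_1Y$ has no irreducible unitary representation of dimension 2 or 3, then $Y=T^3$.*

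*Proof.* **The cohomology ring.** Let $V=H^1(Y;\mathbb F_2)$. Let $W\subset V$ be the reduction of $H^1(Y;\mathbb Z)$, and let $\omega$ be the triple cup product form on $V$. Elements of $W$ have square zero.

For $0\neq a\in W$, Lemma 1(d) and Poincaré duality show that $b\mapsto\omega(a,b,\cdot)$ is an injection $V/\langle a\rangle\to(W/\langle a\rangle)^*$. Hence $V=W$ and $\omega$ is alternating. Moreover, for every $a\neq0$, the form $\omega(a,\cdot,\cdot)$ has kernel exactly $\langle a\rangle$. In particular $b_1(Y)=\dim V=2k+1$ is odd.

We claim that $k\le1$. This is a case of a theorem of Draisma and Shaw [DS], and we include a proof. Suppose $k\ge2$, and let $\xi$ be a vector of $2k+1$ indeterminates over $\mathbb F_2$. The alternating matrix $\omega(\xi,\cdot,\cdot)$ has rank $2k$, and its kernel is spanned by $\xi$. Its vector of principal $2k\times2k$ Pfaffians lies in the kernel, and so equals $F(\xi)\xi$ for a rational function $F$. The coordinates of $\xi$ are coprime, so $F$ is a homogeneous polynomial of degree $k-1$.

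By the Chevalley–Warning theorem, $F$ vanishes at some nonzero $a\in V$. Then $\omega(a,\cdot,\cdot)$ has rank less than $2k$, which is a contradiction.

**Flat connections.** Take $\Sigma$ and $w$ as in (Q5). Since $I^w(Y)\ne0$, there is an $SO(3)$ representation with $w_2\equiv w\pmod 2$. By hypothesis, every such representation is abelian. Its image cannot lie in a circle subgroup, because a flat line bundle has degree zero on $\Sigma$.

So the image is the Klein four-group. The representation is $\mathbb R_a\oplus\mathbb R_b\oplus\mathbb R_{a+b}$ for a plane $\langle a,b\rangle\subset V$, and $w_2=a\cup b$. It follows that $b_1(Y)=3$.

Now $\omega$ is a volume form on $V$, so $w$ determines the plane $\langle a,b\rangle$. There is thus exactly one conjugacy class of such representations. Modulo the determinant-one gauge group, it gives $|V/\langle a,b\rangle|=2$ critical points of the Chern–Simons functional.

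These critical points are nondegenerate. Indeed, a nonzero class in $H^1(Y;\mathbb R_c)$ with $c\neq0$ restricts nontrivially to $\ker c$, and would give an irreducible representation by Lemma 1(e). Therefore $\dim I^w(Y)\le2$.

The operator $\mu(\Sigma)$ shifts the relative $\mathbb Z/8$ grading by 2, so its spectrum is invariant under multiplication by $i$. If $\Sigma$ had genus at least 2, then (Q5) would give four distinct eigenvalues. So every such $\Sigma$ is a torus.

**Conclusion.** Taking components of norm minimizing surfaces, we find that $H_2(Y)$ is generated by non-separating tori. These are incompressible, since $Y$ is irreducible. As $\omega\neq0$, some three of them have nonzero triple intersection number.

No two of these three can be made disjoint. So they are all isotopic into the same Seifert fibered component of the characteristic submanifold. There, each is isotopic to a vertical or a horizontal torus. Three vertical tori have triple intersection number zero, so one of them is horizontal. It is then a fiber of a fibration $Y\to S^1$. A torus bundle with $b_1=3$ is $T^3$. ∎

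This proves the second case of Theorem B.

## 5. Proof of Theorems A and B

We first treat closed manifolds. We prove Theorem A and the zero-volume case of Theorem B together.

Call a group *thin* if it has no irreducible representation of dimension 2 or 3. Quotients of thin groups are thin. A *counterexample* is a closed orientable 3-manifold whose fundamental group is thin and non-abelian.

For Theorem B, consider only unitary representations and only manifolds of zero simplicial volume. The hyperbolic cases below then do not arise, and all the other constructions are unitary.

Suppose that there is a counterexample. By (Q2), there are counterexamples of least simplicial volume. By (Q1) and (Q2), we can choose one of them, $Y$, with the following property:

> Every degree-one map from $Y$ to a counterexample is injective on $\pi_1$.

We will use the fact that a rational homology sphere with abelian fundamental group is a lens space.

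### Step 1. $Y$ is an irreducible toroidal rational homology sphere.

If $Y$ were a nontrivial connected sum, both summands would have abelian fundamental groups, by minimality. This contradicts Lemma 1(a). So $Y$ is prime, and it is irreducible because $\pi_1Y$ is non-abelian. Proposition 6 gives $b_1(Y)=0$.

If $Y$ is atoroidal, it is either hyperbolic or Seifert fibered over $S^2$ with three exceptional fibers. The hyperbolic holonomy, or Lemma 1(c), gives an irreducible projective representation. This lifts by Lemma 1(b), a contradiction.

An incompressible torus $T$ now splits $Y$ into knot manifolds $M_1$ and $M_2$. For $\{i,j\}=\{1,2\}$, Lemmas 1(b) and 2(b) give:

$$\text{No irreducible projective representation of }\pi_1M_i\text{ in }PGL_2(\mathbb C)\text{ kills }\Lambda_j.\tag{3}$$

For Theorem B, replace $PGL_2(\mathbb C)$ by $SO(3)$. Lemma 2(b) also shows that $\pi_1M_i(\lambda_j)$ is thin.

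### Step 2. We may assume that $H_1(M_2,T)=0$ and that $M_2$ contains no essential torus.

The group $\pi_1Y$ surjects onto $H_1(M_1,T)*H_1(M_2,T)$. By Lemma 1(a), one factor is trivial, say the second.

An essential torus $T'\subset M_2$ bounds a knot manifold $M_2'\subset M_2$. By excision, $H_1(M'_2,T')$ is a quotient of $H_1(M_2,T)=0$. So we may replace $T$ by $T'$. By Haken finiteness, this process terminates.

Thus $o_2=1$, and $M_2$ is either hyperbolic or Seifert fibered over a disk with two cone points.

### Step 3. Both $M_1(\lambda_2)$ and $M_2(\lambda_1)$ are lens spaces, and $o_1\le2$.

The pinch $Y\to M_1(\lambda_2)$ of (Q1) kills $\lambda_2$, which is nontrivial in $\pi_1Y$. By minimality, $M_1(\lambda_2)$ is a lens space.

*Suppose that $M_2$ is Seifert fibered,* with regular fiber $f$ and cone orders $a,b$. Killing $f$ and $\Lambda_1$ in $\pi_1M_2$ gives the group of Lemma 1(c) with $c=o_1|\lambda_1\cdot f|$. By (3), we must have $c=1$. So $o_1=1$, and $M_2(\lambda_1)$ fibers over $S^2$ with two exceptional fibers. It has finite homology, so it is a lens space.

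*Suppose that $M_2$ is hyperbolic.* For large $n$, let $\mathcal O$ be the hyperbolic orbifold with underlying space $M_2(\lambda_1)$ given by (Q2). A manifold cover of $\mathcal O$ of finite degree $d$ maps to $M_2(\lambda_1)$ with degree $d$. Hence
$$\|M_2(\lambda_1)\|\le\operatorname{vol}\mathcal O<\operatorname{vol}M_2\le\|Y\|.$$
By minimality, $M_2(\lambda_1)$ is a lens space. Let $p$ be its order, and let $\widetilde K\subset S^3$ be the knot defined before Lemma 5. This knot is hyperbolic.

Suppose that $o_1\ge3$, and set $G=\pi_1M_2/\langle\!\langle\Lambda_1\rangle\!\rangle$. The kernel of the abelianization $G\to\mathbb Z/(o_1p)$ is the fundamental group of the $o_1$-fold cyclic branched cover of $\widetilde K$.

If that cover is hyperbolic, Mostow rigidity extends its holonomy to $G$. The extension takes values in $PGL_2(\mathbb C)$, since the deck transformations preserve orientation. This contradicts (3).

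Otherwise, by (Q4), we have $o_1=3$ and $\widetilde K$ is the figure-eight knot. Its complement has minimal volume, so $p=1$. Its Alexander polynomial is congruent to $t^2+t+1$ modulo 2. So its group surjects onto $\mathbb F_4\rtimes\mathbb Z/3=A_4\subset SO(3)$, with the meridian mapping to an element of order 3. This again contradicts (3). Hence $o_1\le2$.

### Step 4. $M_2$ has a crossing satisfying (1).

Proposition 4 gives a crossing $(z_t,z'_t)$. By compactness of $\operatorname{Hom}(\pi_1M_2,U(2))$, each of its boundary pairs, including the two endpoints, is realized by a limit $\rho$ of irreducible representations.

Suppose that $\rho(\Lambda_1)$ is scalar. Then $\rho$ is reducible by (3). Also $\rho(\lambda_1)^2$ is scalar, because $o_1\le2$. This contradicts Lemma 5.

### Step 5. $M_1$ has a crossing.

If $o_1=1$, apply Proposition 4. So suppose that $o_1=2$, and set
$$p=|\lambda_1\cdot\lambda_2|=|H_1(M_2(\lambda_1))|.$$

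If $p=1$, then $M_2$ is the exterior of a nontrivial knot in $S^3$ with meridian $\lambda_1$. The representation of (Q6) sends $\Lambda_1=2\lambda_1$ to $-I$, contradicting (3). Thus $p\ge2$.

Let $a:\pi_1M_1\to\mathbb Z/2$ be the reduction of a generator of $H^1(M_1;\mathbb Z)$. It is nonzero, and it vanishes on $T$ because $o_1=2$. By Poincaré–Lefschetz duality, the restriction
$$H^1(M_1;\mathbb R_a)\to H^1(T;\mathbb R)$$
has rank one. Choose a cocycle $u$ that is nonzero on $T$, and form the representations $\rho_s$ of Lemma 1(e).

Suppose that $u(\lambda_1)=0$. Scale $u$ so that $u(\mu_1)=1$ for a curve $\mu_1$ dual to $\lambda_1$. Then $u(\lambda_2)=\pm p$. The representation $\rho_{1/(2p)}$ is irreducible because $1/p\notin\mathbb Z$, and it sends $\Lambda_2=\lambda_2$ to $-I$. This contradicts (3).

We may therefore scale $u$ so that $u(\Lambda_1)=1$. Then $\big(e(su),e(-su)\big)$, for $s\in[0,1]$, is a crossing.

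### Conclusion in the closed case

By Steps 4 and 5 and Proposition 3, the group $\pi_1Y$ has an irreducible $U(3)$ representation. This contradicts thinness. Theorem B and the closed case of Theorem A follow.

### Manifolds with boundary

Suppose that $Y$ is compact and orientable, with thin non-abelian fundamental group. Cap off any boundary spheres. By Lemma 1(a), some prime summand has non-abelian fundamental group, so we may assume that $Y$ is irreducible. By the closed case, $\partial Y\neq\emptyset$.

If $\chi(Y)<0$, then $H_2(Y)$ is free of rank at most $b_1(Y)-2$. Fix a nonzero $a\in H^1(Y;\mathbb F_2)$. The classes $b$ for which $a\cup b$ vanishes on $H_2(Y;\mathbb Z)$ form a subspace of dimension at least 2. This contradicts Lemma 1(d).

So $\partial Y$ consists of tori. They are incompressible, since $Y$ is not a solid torus. Fill them all along slopes that are sufficiently long on hyperbolic JSJ pieces, and at sufficiently large distance from the fiber on Seifert pieces.

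Hyperbolic pieces remain hyperbolic, by Thurston's Dehn surgery theorem. Seifert pieces with hyperbolic base orbifold keep that property. The only other possibility for a piece meeting $\partial Y$ is that $Y$ is the twisted $I$-bundle over the Klein bottle. In that case the filling can be chosen with base $S^2(2,2,n)$, where $n\geq3$.

In every case the JSJ tori remain incompressible, and the filled manifold has non-abelian fundamental group. That group is a quotient of $\pi_1Y$, so it is thin. This contradicts the closed case, and completes the proof of Theorem A. ∎

**Remark.** Step 5 avoids the pinch onto the twisted $I$-bundle over the Klein bottle in [GSZ, Proposition 4.5], which appears to need an additional hypothesis. For the Seifert manifold over a disk with invariants $(2,1)$ and $(6,1)$, the longitude has order 2 and meets the fiber three times. In the twisted $I$-bundle, the longitude meets the central slope once. A degree-one map restricting to a homeomorphism of boundaries would have to preserve both slopes. The results of [GSZ] quoted in Section 2 do not depend on that proposition.

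## 6. Proof of Theorem C

We use the following result [BS, Theorem 2.2], which refines [Ku, Theorem 3.4].

> Assume (QRH), and fix an affine algebraic group $G$ over $\mathbb Z$. If a group with a presentation of length $\ell$ has a homomorphism to $G(\mathbb C)$ with non-abelian image, then it has one to $G(\mathbb F_p)$ with non-abelian image, for some prime $p$ with $\log p\le\mathrm{poly}(\ell)$.

From a triangulation of $Y$ with $n$ tetrahedra, one can compute in polynomial time a presentation of $\Gamma=\pi_1Y$, the number $b_1(Y)$, and whether $Y$ is orientable. A closed non-orientable 3-manifold has infinite fundamental group. We may therefore assume throughout that $Y$ is orientable.

**(1)** Theorem A gives a non-abelian representation of $\Gamma$ in $GL_3(\mathbb C)$. So there is one in $GL_3(\mathbb F_p)$ with $\log p\le\mathrm{poly}(n)$. Its image has order less than $p^9$.

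**(2)** If $Y$ is not a lens space, then either $b_1(Y)>0$ or $\Gamma$ is non-abelian. The first condition is checked directly. In the second case, the certificate consists of $p$ and the images of the generators under the representation in (1). The verifier checks that the matrices are invertible, that they satisfy the relations, and that some two of them do not commute.

**(3)** Suppose first that $\Gamma$ is finite. By geometrization, it is isomorphic to a subgroup of $U(2)$ acting freely on $S^3$. It therefore has a cyclic normal subgroup with quotient $1$, $\mathbb Z/2$, $A_4$, $S_4$ or $A_5$. Each of these quotients has order at most 60 and exponent dividing 60. Consequently:

* (i) every finite quotient of $\Gamma$ of exponent dividing 60 has order at most 3600;
* (ii) every finite cover of $Y$ has $b_1=0$;
* (iii) any two 60th powers in $\Gamma$ commute.

Now suppose that $\Gamma$ is infinite. We give a short certificate that one of these properties fails.

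*Suppose that (i) fails.* Let $H$ be a smallest quotient violating it. A minimal normal subgroup of $H$ has the form $E^k$ with $E$ simple, and $|H/E^k|\le3600$ by the choice of $H$.

The quotient $H/E^k$ acts irreducibly on $E^k$ if $E$ is abelian, and transitively on the factors otherwise. In both cases $k\le3600$. By the classification of finite simple groups, only finitely many $E$ have exponent dividing 60. So $|H|$ is bounded by an absolute constant, and the surjection $\Gamma\to H$ is the certificate.

*Suppose that (i) holds.* Let $\Gamma/\Gamma'$ be a finite quotient of exponent dividing 60 of largest order. Every other such quotient factors through it, since the class of these groups is closed under subdirect products. The cover $Y'$ corresponding to $\Gamma'$ has at most $3600n$ tetrahedra.

If $\Gamma'$ is abelian, then $b_1(Y')>0$, and this cover certifies the failure of (ii).

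Otherwise, apply (1) to $Y'$, and induce the resulting representation up to $\Gamma$. This gives a finite quotient $H\subset GL_m(\mathbb F_p)$ of $\Gamma$, with $m\le10800$ and $\log p\le\mathrm{poly}(n)$, in which $\Gamma'$ has non-abelian image.

By the choice of $\Gamma'$, that image lies in the subgroup of $H$ generated by 60th powers. So there are $g,h\in H$ with $[g^{60},h^{60}]\ne1$. By the reachability lemma of Babai and Szemerédi [BSz], every element of a finite group $H$ can be computed from any generating set by a straight-line program of length $O(\log^2|H|)$. The representation, together with such programs for $g$ and $h$, certifies the failure of (iii).

Each of these certificates can be checked in polynomial time, and none of them exists when $\Gamma$ is finite. ∎

## References

* [BH] H. Boden, B. Himpel, *Splitting the spectral flow and the SU(3) Casson invariant for spliced sums*, arXiv:0804.1350.
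* [BP] M. Boileau, J. Porti, *Geometrization of 3-orbifolds of cyclic type*, Astérisque 272 (2001).
* [BS] J. Baldwin, S. Sivek, *3-manifold decision problems and Riemann hypotheses*, arXiv:2611.06705.
* [BSz] L. Babai, E. Szemerédi, *On the complexity of matrix group problems I*, FOCS 1984.
* [CGLS] M. Culler, C. Gordon, J. Luecke, P. Shalen, *Dehn surgery on knots*, Ann. of Math. 125 (1987).
* [CM] C. Cao, G. R. Meyerhoff, *The orientable cusped hyperbolic 3-manifolds of minimum volume*, Invent. Math. 146 (2001).
* [DIS] A. Daemi, N. Iida, C. Scaduto, *Rank three instantons, representations and sutures*, arXiv:2402.10448.
* [DS] J. Draisma, R. Shaw, *Singular lines of trilinear forms*, Linear Algebra Appl. 433 (2010).
* [GSZ] S. Ghosh, S. Sivek, R. Zentner, *Rational homology 3-spheres and SL(2,ℂ) representations*, arXiv:2310.17965.
* [HL] J. Hom, T. Lidman, *Dehn surgery and nonseparating two-spheres*, Open Book Series 5 (2022).
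* [HP] N. Hoffman, K. Petersen, *Small PSL(2,𝔽) representations of Seifert fiber space groups*, arXiv:2209.05478.
* [Kl] E. Klassen, *Representations of knot groups in SU(2)*, Trans. Amer. Math. Soc. 326 (1991).
* [KM] P. Kronheimer, T. Mrowka, *Knots, sutures, and excision*, J. Differential Geom. 84 (2010).
* [Ku] G. Kuperberg, *Knottedness is in NP, modulo GRH*, Adv. Math. 256 (2014).
* [LS] M. Lackenby, S. Schleimer, *Recognising elliptic manifolds*, arXiv:2205.08802.
* [Mo] K. Motegi, *Haken manifolds and representations of their fundamental groups in SL(2,ℂ)*, Topology Appl. 29 (1988).
* [NZ] W. Neumann, D. Zagier, *Volumes of hyperbolic three-manifolds*, Topology 24 (1985).
* [Ro] Y. Rong, *Degree one maps between geometric 3-manifolds*, Trans. Amer. Math. Soc. 332 (1992).
* [So] T. Soma, *The Gromov invariant of links*, Invent. Math. 64 (1981).
* [Th] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes, Chapters 5–6.
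* [Wi] D. Wise, *Linearity of graph manifold groups*, arXiv:2610.13801.
* [WY] X. Wu, S. Ye, *3-manifold groups are linear*, arXiv:2610.17608.
* [Ze] R. Zentner, *Integer homology 3-spheres admit irreducible representations in SL(2,ℂ)*, Duke Math. J. 167 (2018).
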